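\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sW}{{\mathcal W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Segre products with two large linear factors]
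{Defective secant varieties of Segre products with two large linear factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be any projective variety of dimension at least two. We prove that, for large $m$ and $n$, the Segre product $\P^m\times\P^n\times Y$ has defective secant varieties only in the classical unbalanced range, unless $Y$ is a surface of minimal degree. Every surface of minimal degree is a true exception. As a consequence, the known series of balanced defective Segre-Veronese varieties with two growing linear factors account for all the varieties $Y$ that can carry such a series.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an irreducible variety that spans $\P^M$. Its \emph{$s^{\mathrm{th}}$ secant variety} $\sigma_s(X)$ is the closure of the set of points lying in the span of $s$ points of $X$. Counting parameters, one finds
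\[
\dim\sigma_s(X)\le\min\{s(\dim X+1)-1,\ M\}.
\]
The right hand side is the \emph{expected dimension}, and $\sigma_s(X)$ is \emph{defective} when the inequality is strict.

The defective Veronese varieties were determined by Alexander and Hirschowitz~\cite{AH}. For Segre varieties there is a conjectural list~\cite{AOP}, supported by the work of Strassen~\cite{St} and Lickteig~\cite{Li}. For Segre-Veronese varieties the answer is known for products of lines~\cite{LP} and when all degrees are at least three~\cite{GO,ABGO}, and Ballico~\cite{Ba} proved a criterion for adding a line as a factor. For arbitrary degrees, Taveira Blomenhofer and Casarotti~\cite{TC} showed that a defective $s$ lies within $\dim X+1$ of the expected generic rank.

The known infinite series of defective varieties with three or more factors are of two kinds. In the \emph{unbalanced} ones, one linear factor is very large. The other kind occurs among products $\P^m\times\P^n\times Y$. For $m$ and $n$ both growing, Strassen~\cite{St} found a series with $Y=\P^2$, and Catalisano, Geramita and Gimigliano~\cite{CGG} found one with $Y$ the Veronese surface. Abo and Brambilla~\cite{AB} found many more, with $Y$ a rational normal curve or $\P^1\times\P^1$ in bi-degree $(1,e)$. For such products the generic rank is only linear in $\dim X$, so the interval left open by~\cite{TC} contains a positive proportion of all ranks.

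The purpose of this paper is to explain this list and to show that it cannot be extended. Let $Y\subset\P^r$ be an arbitrary irreducible non-degenerate variety of dimension at least two. It may be singular, a cone, or itself defective. We prove that if $Y$ is not a surface of minimal degree, $m\le n$, and $m$ is large in terms of $r$, then $\P^m\times\P^n\times Y$ has a defective secant variety if and only if
\[
n\ge r(m+1)-\dim Y+2,
\]
which is the unbalanced range (Theorem~\ref{th:main}). Conversely, each surface of minimal degree has infinitely many balanced defective products (Example~\ref{ex:minimal}). The theorem proves the conjecture of~\cite{AOP} for tensors of any order with two sides that are long compared with the others. In the same range it gives a positive answer to the question, raised in~\cite{ABGO}, whether a defective Segre-Veronese variety with five or more factors must be unbalanced.

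The idea of the proof is to move the points of $Y$ onto a cuspidal curve of arithmetic genus one. All but $\dim Y-1$ of the conditions imposed by each double point then describe a homomorphism between two semistable vector bundles, and the space of these homomorphisms has the expected dimension. This is a variant of Hirschowitz's lemma on general bundles (see~\cite[Theorem~1.2]{RT}). To control the remaining conditions we let the points collide in a bounded number of large groups; collisions were used for secant varieties in~\cite{GO}. In the limit, the bundles depend only on the subspaces spanned by each group, while the remaining conditions depend on freely chosen bases of these subspaces. We show that a defect then forces a matrix of linear forms of bounded size. An inequality of Clifford type shows that this matrix exists only on a surface of minimal degree.

\section{Preliminaries}

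We work over $\C$. Let $A$, $B$ and $U$ be vector spaces of dimensions $a$, $b$ and $h$, with $2\le a\le b$ and $h\ge4$. Let $Y\subset\P U$ be an irreducible non-degenerate variety of dimension $v+1\ge2$. We write
\begin{itemize}
\item[-] $X$ for the Segre product $\P A\times\P B\times Y\subset\P(A\otimes B\otimes U)$,
\item[-] $N=abh$ and $d=\dim X+1=a+b+v$,
\item[-] $\widehat T_uY\subset U$ for the tangent space to the affine cone $\widehat Y$ at a smooth point $u$,
\item[-] $F(u)$ for the bilinear form $F(\cdot,\cdot,u)$, if $F$ is a trilinear form on $A\times B\times U$,
\item[-] $\varepsilon=1/(5h^2)$ and $\kappa=\varepsilon/h$,
\item[-] $O(1)$ for a quantity bounded in terms of $h$ alone.
\end{itemize}
We say that $a$ is \emph{large} if it exceeds a bound depending only on $h$ and on the integer $J$ introduced below. In the end $J$ is chosen in terms of $h$.

\begin{theorem}[Terracini's Lemma]
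The codimension of $\sigma_s(X)$ equals the dimension of the space of trilinear forms that vanish on
\[
A\otimes\beta_i\otimes u_i+\alpha_i\otimes B\otimes u_i+\alpha_i\otimes\beta_i\otimes\widehat T_{u_i}Y,\qquad 1\le i\le s,
\]
for general $(\alpha_i,\beta_i,u_i)\in A\times B\times\widehat Y$.
\end{theorem}

The expected codimension is $\max\{0,N-sd\}$. It is attained for all $s$ as soon as it is attained for the \emph{critical values} $s=\lfloor N/d\rfloor$ and $s=\lceil N/d\rceil$.

\begin{remark}\label{rem:unbalanced}
Let $c=(h-1)a-v-1$ be the codimension of $\P A\times Y$, and let $s\le b$ and $s<ah$. By~\cite[Proposition~3.9]{BL}, $\sigma_s(X)$ has dimension $sd-1$ if $s\le c+1$, and it is the variety of $b\times ah$ matrices of rank at most $s$ if $s\ge c+2$. Hence $\sigma_{c+2}(X)$ is defective if $b\ge c+3$, and no secant variety is defective if $b=c+2$. If $b\le c+1$, then $b\le N/d\le c+1$, so the critical values satisfy
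\begin{equation}\label{eq:critical}
b\le s\le(h-1)a-v .
\end{equation}
\end{remark}

\begin{proposition}\label{prop:cone}
Let $e=h-v-1$. There are maps $g_\zeta(t,z)$, holomorphic in $\zeta\in\C$ near $0$ and in $(t,z)$ in any given bounded subset of $\C\times\C^v$, such that $g_\zeta$ parametrizes an open subset of a projective transform of $Y$ for $\zeta\ne0$, and
\[
g_0(t,z)=(1,t,\dots,t^e,z_1,\dots,z_v).
\]
\end{proposition}

\begin{proof}
General linear forms $\ell_1,\dots,\ell_v$ cut $Y$ in an irreducible curve that spans a $\P^e$. At a general point of this curve, we can complete them by linear forms $x_0,\dots,x_e$ so that $t=x_1/x_0$ and the $z_\nu=\ell_\nu/x_0$ are local coordinates on $Y$, and $x_i/x_0\equiv t^i$ modulo $(t^{i+1},z)$. Substitute $(\zeta t,\zeta^hz)$ for $(t,z)$, divide $x_i$ by $\zeta^i$, and divide $\ell_\nu$ by $\zeta^h$.
\end{proof}

The cone $Y_0$ parametrized by $g_0$ contains the curve $\Gamma$ parametrized by
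\[
\gamma(t)=(1,t,\dots,t^{h-2},t^h).
\]
The tangent space to $\widehat Y_0$ at $\gamma(t)$ is $\langle\gamma(t),\gamma'(t)\rangle\oplus K$, where $K\subset U$ is the span of the last $v$ coordinate vectors.

\begin{remark}\label{rem:curve}
The curve $\Gamma$ has arithmetic genus one, with an ordinary cusp at $t=\infty$. We identify its smooth locus with $\C$. The line bundle $\sL=\sO_\Gamma(1)$ has degree $h$, and $H^0(\sL)=U^*$. We use the following standard facts (see~\cite{BK}), writing $\hom$ for $\dim\Hom$.

The degree of a coherent sheaf is its Euler characteristic. If one of $\sF$ and $\sG$ is locally free, then $\Ext^1(\sF,\sG)=\Hom(\sG,\sF)^*$ and
\[
\hom(\sF,\sG)-\hom(\sG,\sF)=\rank\sF\deg\sG-\rank\sG\deg\sF .
\]
Two divisors of the same degree on the smooth locus are linearly equivalent if and only if their points have the same sum in $\C$. At the cusp, a torsion-free sheaf is a direct sum of copies of $\sO$ and of its normalization $\widetilde\sO$.

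Stable vector bundles exist for every coprime rank and degree~\cite{BD}. Taking direct sums and twisting, we get semistable bundles of every rank and determinant.
\end{remark}

\section{Vector bundles on the cuspidal curve}

Let $W$ be a vector space. Consider vectors $w_1,\dots,w_s\in W$ and points $x_1,\dots,x_s\in\C$, where vectors attached to the same point are linearly independent. We set
\[
\sE(w,x)=W\otimes\sO+\sum_{i=1}^s w_i\otimes\sO(x_i).
\]
This is a vector bundle of rank $\dim W$ and degree $s$. Let $y_1,\dots,y_J$ be the distinct points among the $x_i$. The bundle depends only on the subspaces $W_l=\langle w_i\mid x_i=y_l\rangle$, so we also denote it by $\sE(W_\bullet)$. Put $n_l=\dim W_l$.

\begin{proposition}\label{prop:bundles}
Fix distinct points $y_l$, and suppose that $1\le n_l\le\frac14\min\{\dim W,\ s-\dim W\}$ for all $l$. Let the $W_l$ be general, let $\sE=\sE(W_\bullet)=\sE(w^0,x^0)$, and let $\varphi_0:W\otimes\sO\to\sE$ be the inclusion.
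\begin{itemize}
\item[(i)] $\sE$ is semistable. This also holds if all $n_l=1$ and $s\ge\dim W$.
\item[(ii)] For each $j$, a general linear map $W_j\to\Hom(\sO(y_j),\sE)$ is induced by an isomorphism $\sE(W'_\bullet)\cong\sE$, for suitable subspaces $W'_l$ with $W'_j=W_j$.
\item[(iii)] Let $\mathcal U$ be the variety of triples $(x,w,\varphi)$ such that $\varphi:W\otimes\sO\to\sE$ and $\varphi(w_i)$ vanishes at $x_i$ for all $i$. Near $(x^0,w^0,\varphi_0)$, the variety $\mathcal U$ is smooth over the hyperplane $\sum x_i=\sum x_i^0$, and $\varphi$ induces an isomorphism $\sE(w,x)\cong\sE$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $W_0=0$ and $n_0=0$, and let $j\in\{0,\dots,J\}$. We first show that every endomorphism of $W/W_j$ preserving the images of the $W_l$ is a scalar. By Kac's theorem on the fundamental region~\cite{Kac}, general subspaces of dimensions $n_l$ in a space of dimension $f$ have this property if $2n_l<f$ for all $l$ and $\sum n_l\ge2f$. Let $f=\dim W-n_j$. If $s-n_j\ge2f$, the theorem applies directly. Otherwise, consider the dual of the kernel of $\bigoplus_{l\ne j}W_l\to W/W_j$, with its general subspaces $W_l^*$. This configuration has the same endomorphisms. Its dimension is $s-\dim W<f$, so the theorem applies to it. If all $n_l=1$, $j=0$ and $s>\dim W$, the assertion is clear.

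Now fix $m\ne j$ in $\{1,\dots,J\}$. Consider the equations $\varphi(w_i)(x_i)=0$ for the indices $i$ with $x_i^0\ne y_j$ (all indices if $j=0$). We claim that their differential at $(x^0,w^0,\varphi_0)$ is onto, even if we allow only the following variations:
\begin{itemize}
\item[-] arbitrary variations of these $w_i$,
\item[-] variations of $\varphi$ that vanish on $W_j$,
\item[-] a common translation of the points $x_i$ lying at $y_m$.
\end{itemize}
The cokernel of $\varphi_0$ at $y_l$ is identified with $W_l$ by the residue. So modulo the variations of the $w_i$, the target of the differential is $\bigoplus_{l\ne j}\End W_l$. The translation maps to the identity of $W_m$. The sections of $\sE$ are the functions $w+\sum_l r_l/(t-y_l)$ with $w\in W$, $r_l\in W_l$ and $\sum r_l=0$. Hence an element $(\eta_l)$ that is orthogonal to the image for the trace form satisfies $\operatorname{tr}\eta_m=0$ and
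\[
\sum_{l\ne j}\eta_l(r_l)\in W_j\quad\text{whenever}\quad\sum_{l\ne j}r_l\in W_j .
\]
Thus the $\eta_l$ are induced by an endomorphism of $W/W_j$. This endomorphism is a scalar, and the trace condition makes it zero. This proves the claim.

Let $(x,w,\varphi)$ be a nearby solution of all $s$ equations, with $\varphi$ taking values in $\sE$ or in a small deformation $\sE'$ of $\sE$ with the same determinant. Then $\varphi$ extends to an injection $\sE(w,x)\to\sE'$, which is an isomorphism because the degrees agree. In particular $\sum x_i=\sum x_i^0$. So if only the translation is allowed to move the points, they do not move at all. Parts (ii) and (iii) now follow from the implicit function theorem, with $j=0$ in (iii).

It remains to prove (i). After a large twist, any two bundles with the same rank and determinant are extensions of the same line bundle by a trivial bundle. So $\sE$ has deformations $\sE'$ with the same determinant that are semistable and arbitrarily close to $\sE$. Since $h^0(\sE)=s$, we have $H^1(\sE)=0$, and sections of $\sE$ extend to the deformation. The claim for $j=0$ then gives $\sE'\cong\sE(w,x^0)$ for some $w$, and we conclude because semistability is open. In the remaining case, where all $n_l=1$ and $s=\dim W$, we have $\sE=\bigoplus\sO(y_l)$.
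\end{proof}

Given subspaces $A_l\subset A$ and $B_l\subset B$ of dimension $n_l$, with $\sum n_l=s$, we put
\[
\sP=\sE(A_\bullet),\qquad\sQ=\sE(B_\bullet)^\vee\otimes\sL\subset B^*\otimes\sL,\qquad\chi=abh-s(a+b).
\]
Then $\Hom(\sP,\sQ)$ is the space of trilinear forms $F$ such that, for all $l$,
\begin{equation}\label{eq:hom}
F(A_l,B,\gamma(y_l))=F(A,B_l,\gamma(y_l))=F(A_l,B_l,\gamma'(y_l))=0 .
\end{equation}
Suppose that the subspaces are general and that $5n_l\le\min\{a,s-b\}$. Then $\sP$ and $\sQ$ are semistable. Lowering one $n_l$ by one, we also get semistable bundles $\sP^-\subset\sP$ and $\sQ^+\supset\sQ$, both inclusions being of colength one. By Remark~\ref{rem:curve},
\begin{equation}\label{eq:dim}
\hom(\sP,\sQ)=\max\{\chi,0\}\ \text{ if }\chi\ne0,\qquad
\hom(\sP,\sQ)\le\hom(\sP^-,\sQ)=b\ \text{ if }\chi=0 .
\end{equation}

Let $y\in\C$, let $\lambda\in\Hom(\sP,\sQ)$, and let $k$ be an element of
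\[
U/\langle\gamma(y),\gamma'(y)\rangle=H^0(\sL(-2y))^*=\Ext^1(\sL(-y),\sO(y)).
\]
We define a bilinear form
\[
\Omega_{\lambda,k}:\Hom(\sO(y),\sP)\times\Hom(\sQ,\sL(-y))\to\C,\qquad(\varphi,\psi)\mapsto k(\psi\lambda\varphi).
\]

\begin{proposition}\label{prop:rank}
In the situation above, suppose that $a$ is large, $b\le(h-1-\varepsilon)a$ and $0\le\chi\le2h^2a$.
\begin{itemize}
\item[(i)] The maps $\lambda$ of rank at most $\rho$ form a set whose dimension is bounded in terms of $h$ and $\rho$.
\item[(ii)] If $k\ne0$, then $\rank\Omega_{\lambda,k}\ge\kappa\rank\lambda-O(1)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mu=s/a$, $\tau=s/b$ and $\theta=\chi/(ab)$. The slopes of $\sP$ and $\sQ$ are $\mu$ and $\mu+\theta=h-\tau$. The hypotheses give
\[
a\theta\le b\theta\le2h^2,\qquad\mu\ge\tau\ge1+\kappa,\qquad\mu+\theta\ge h/2\ge2 .
\]
Let $\sM$ be a torsion-free sheaf. We have
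\begin{equation}\label{eq:near}
\begin{aligned}
\hom(\sP,\sM)&\le(a\theta+1)\rank\sM&&\text{if all slopes of $\sM$ are at most $\mu+\theta$,}\\
\hom(\sM,\sQ)&\le(b\theta+1)\rank\sM&&\text{if all slopes of $\sM$ are at least $\mu$.}
\end{aligned}
\end{equation}
Here the slopes are those of the Harder--Narasimhan filtration. To prove this, we may assume that $\sM$ is semistable with slope in $[\mu,\mu+\theta]$. The two numbers are then at most $\hom(\sP^-,\sM)$ and $\hom(\sM,\sQ^+)$, which Remark~\ref{rem:curve} computes.

Let $\sI$ be the image of $\lambda$. All its slopes lie in $[\mu,\mu+\theta]\subset[1,h]$. Torsion-free sheaves of rank at most $\rho$ with slopes in $[1,h]$ form a bounded family. So (i) follows by applying \eqref{eq:near} to $\sI$.

For (ii), let $\rho=\rank\lambda$, so that $\theta\rho=O(1)$. We first replace $\sP$ and $\sQ$ by $\sI$. Let $\sM$ be a line bundle, and let $\sF$ be a sheaf all of whose subsheaves satisfy $\deg\sF'\le(\deg\sM-\kappa)\rank\sF'+c_0$. Then $\hom(\sM,\sF)\le c_0/\kappa$. Indeed, the subsheaf generated by all maps from $\sM$ contains some $\sM^{\oplus r}$ with finite colength $\ell$. Therefore $\kappa r+\ell\le c_0$, while $\hom(\sM,\sF)\le r+\ell$.

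Let $\sK=\ker\lambda$. By semistability, the subsheaves of $\sK^\vee$ satisfy $\deg\sF'\le-\mu\rank\sF'+\theta\rho$, and those of $\sQ/\sI$ satisfy $\deg\sF'\le(h-\tau)\rank\sF'+\theta\rho$. Hence $\hom(\sK,\sO(y))$ and $\hom(\sL(-y),\sQ/\sI)$ are $O(1)$. By duality, the maps
\[
\Hom(\sO(y),\sP)\to\Hom(\sO(y),\sI),\qquad\Hom(\sQ,\sL(-y))\to\Hom(\sI,\sL(-y))
\]
have cokernels of dimension $O(1)$. So it suffices to bound from below the rank $R$ of the form $k(\psi\varphi)$ on the two target spaces.

Let $0\to\sO(y)\to\sW\to\sL(-y)\to0$ be the non-split extension defined by $k$. By duality, a map $\varphi:\sO(y)\to\sI$ lies in the kernel of our form if and only if it extends to $\sW$. Thus
\[
R\ge\deg\sI-\rho-\hom(\sW,\sI).
\]
Suppose that the slopes of $\sW$ are at most $\mu+\theta$. Then $\hom(\sI,\sW)=O(1)$ by \eqref{eq:near}, so $\hom(\sW,\sI)=2\deg\sI-h\rho+O(1)$. Hence $R\ge(\tau-1)\rho-O(1)$, as desired.

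Otherwise $\sW$ has a saturated subsheaf $\sM_1$ of rank one and degree greater than $\mu+\theta$. Every map $\sW\to\sI$ vanishes on $\sM_1$. The map $\sO(y)\to\sW/\sM_1$ is injective, because $\deg\sM_1>2$, and it is not onto, because $k\ne0$. So there is a sheaf $\sM\subset\sW/\sM_1$ containing $\sO(y)$ with colength one, and $\hom(\sW,\sI)\le\hom(\sM,\sI)$. Either $\sM=\sO(y+x)$ for a smooth point $x$, or $\sM=\widetilde\sO(y)$. In the first case \eqref{eq:near} gives $\hom(\sM,\sI)=\deg\sI-2\rho+O(1)$, so $R\ge\rho-O(1)$.

In the second case, let $\sI^\flat\subset\sI$ be the largest $\widetilde\sO$-submodule, and let $\sI^\sharp=\widetilde\sO\sI$. Both are direct images of vector bundles on $\P^1$, so they are direct sums of sheaves of rank one, each determined by its degree. We have $\hom(\sM,\sI)=h^0(\sI^\flat(-y))$. The local structure at the cusp shows that $\sI/\sI^\flat$ and $\sI^\sharp/\sI$ have the same length $\ell$.

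Let $p=\lceil\mu\rceil-1\ge1$. The summands of $\sI^\flat$ have degree at most $\mu+\theta$. By \eqref{eq:near}, all but $O(1)$ of them have degree at most $p$. Hence $h^0(\sI^\flat(-y))\le(p-1)\rho+O(1)$, and $R\ge(\mu-p)\rho-O(1)$. This suffices if $\mu-p\ge1/2$.

If $\mu-p<1/2$, then $p\ge2$, because $\mu\ge2-\theta$. Each summand of $\sI^\sharp$ receives a non-zero map from $\sP$, and so has degree at least $p+1$. Therefore $\ell\ge\rho/2-O(1)$. Let $\mathfrak m$ be the ideal of the cusp. The summands of $\mathfrak m\sI^\sharp\subset\sI^\flat$ have degree at least $p-1\ge1$. Thus $H^1(\sI^\flat(-y))=0$ and $h^0(\sI^\flat(-y))=\deg\sI-\ell-\rho$. It follows that $R\ge\ell\ge\rho/2-O(1)$.
\end{proof}

\section{Collisions of double points}

A \emph{configuration} $D$ on $Y$ consists of the following data, for $1\le l\le J$: a smooth point $u_l\in\widehat Y$, a vector $u_l'\in\widehat T_{u_l}Y$ independent of $u_l$, and subspaces $A_l\subset A$ and $B_l\subset B$ of dimension $n_l$. Let $s=\sum n_l$. As in \eqref{eq:hom}, we define $\Lambda(D)$ to be the space of trilinear forms $F$ with
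\[
F(A_l,B,u_l)=F(A,B_l,u_l)=F(A_l,B_l,u_l')=0\quad\text{for all }l .
\]
For $F\in\Lambda(D)$ and $k\in U/\langle u_l,u'_l\rangle$, the restriction of $F(k)$ to $A_l\times B_l$ is well defined, and we denote it by $F_l(k)$. We also put $K_l=\widehat T_{u_l}Y/\langle u_l,u_l'\rangle$, which has dimension $v$, and
\[
Z_l(D)=\{F\in\Lambda(D)\mid\rank F_l(k)<h\text{ for some non-zero }k\in U/\langle u_l,u'_l\rangle\}.
\]
This is a closed cone. Finally, partition $\{1,\dots,s\}$ into sets $S_l$ of size $n_l$, and choose bases $(\alpha_i)_{i\in S_l}$ of $A_l$ and $(\beta_i)_{i\in S_l}$ of $B_l$. They give $sv$ linear conditions on $\Lambda(D)$:
\begin{equation}\label{eq:normal}
F(\alpha_i,\beta_i,K_l)=0\qquad(1\le l\le J,\ i\in S_l).
\end{equation}

\begin{proposition}\label{prop:limit}
The codimension of $\sigma_s(X)$ is at most the dimension of the space of solutions of \eqref{eq:normal} in $\Lambda(D)$.
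\end{proposition}

\begin{proof}
Let $c_l$ be a curve germ in $\widehat Y$ with $c_l(0)=u_l$ and $c_l'(0)=u'_l$. Consider the tangent spaces at the points $\alpha_i\otimes\beta_i\otimes c_l(i\zeta)$, for $i\in S_l$, and let $\zeta$ tend to $0$. The limit of their span contains $A_l\otimes B\otimes u_l$, $A\otimes B_l\otimes u_l$ and the spaces $\alpha_i\otimes\beta_i\otimes\widehat T_{u_l}Y$. For distinct $i,j\in S_l$, the span contains both $\alpha_i\otimes\beta_j\otimes c_l(i\zeta)$ and $\alpha_i\otimes\beta_j\otimes c_l(j\zeta)$. So the limit contains $\alpha_i\otimes\beta_j\otimes u'_l$. We conclude by Terracini's lemma and semicontinuity.
\end{proof}

\begin{proposition}\label{prop:dependent}
Let the bases be general. If the $sv$ conditions \eqref{eq:normal} do not have maximal rank on $\Lambda(D)$, then they have a non-zero solution in some $Z_l(D)$.
\end{proposition}

\begin{proof}
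We differentiate a linear relation, as in the theory of contact loci~\cite{CC}. By assumption, the conditions are dependent and have a solution $F^0\ne0$. Choose an index $i\in S_l$ that occurs in a relation. Let $\Lambda_1\subset\Lambda(D)$ be cut out by the conditions with all the other indices. For $(\alpha,\beta)\in A_l\times B_l$ near $(\alpha_i,\beta_i)$, the map
\[
\Lambda_1\to K_l^*,\qquad F\mapsto F(\alpha,\beta,\cdot)
\]
has constant rank $r<v$. Let $k=k(\alpha,\beta)\ne0$ be a holomorphically varying vector that annihilates its image. Choose a subspace $\Lambda_2\subset\Lambda_1$ of dimension $r+1$ that contains $F^0$ and maps onto the image at $(\alpha_i,\beta_i)$. The kernel of the map on $\Lambda_2$ is then a line $[F]$, varying holomorphically with $(\alpha,\beta)$.

Differentiate the identity $G(\alpha,\beta,k(\alpha,\beta))=0$ for fixed $G\in\Lambda_2$, and then put $G=F$. The term containing the derivative of $k$ vanishes, because $F(\alpha,\beta,K_l)=0$. So $\alpha$ and $\beta$ lie in the left and right kernels of $F_l(k)$. Therefore the fiber of the map $(\alpha,\beta)\mapsto([F],[k])$ through $(\alpha_i,\beta_i)$ lies in a linear space of codimension $2\rank F^0_l(k)$. The target $\P\Lambda_2\times\P K_l$ has dimension at most $2v-2$. Hence $\rank F^0_l(k)<v<h$.
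\end{proof}

The next proposition shows that these cones are small. It is essential that the bound does not depend on $J$.

\begin{proposition}\label{prop:small}
There is a constant $C$, depending only on $h$, with the following property. Let $J\ge10h/\kappa$ and let $a$ be large. Suppose that
\begin{equation}\label{eq:range}
b\le(h-1-\varepsilon)a,\qquad|\chi|\le2h^2a,\qquad|n_l-s/J|\le2\ \text{ for all }l .
\end{equation}
Then, for a general configuration $D$, the dimension of $\Lambda(D)$ is at most $\max\{\chi,0\}$ if $\chi\ne0$ and at most $b$ if $\chi=0$. Moreover $\dim Z_l(D)\le C$ for all $l$.
\end{proposition}

\begin{proof}
These dimensions are upper semicontinuous functions of the vectors $u_l,u_l'$ and of the subspaces. By Proposition~\ref{prop:cone}, the data $u_l=\gamma(y_l)$, $u'_l=\gamma'(y_l)$ are a limit of data on projective transforms of $Y$. So it suffices to check each bound for one choice of subspaces with these data.

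From \eqref{eq:range} we get $s-b\ge\kappa b$ and $5n_l\le\min\{a,s-b\}$. Take general subspaces. Then $\Lambda(D)=\Hom(\sP,\sQ)$, and the first assertion is \eqref{eq:dim}. We may now assume that $\chi\ge0$.

Fix $l$, and put $y=y_l$ and $n=n_l$. If $F$ corresponds to $\lambda$, then $F_l(k)$ is the restriction of $\Omega_{\lambda,k}$ to the images of $A_l$ and $B_l$. By Proposition~\ref{prop:bundles}(ii), we can change the subspaces, keeping $\sP$ and $\sQ$, so that these images are spanned by general $n$-tuples $(\varphi_i)$ and $(\psi_i)$.

Let $\Omega$ be a bilinear form of rank at least $r$, where $h\le r\le n$. The pairs of $n$-tuples for which the matrix $(\Omega(\varphi_i,\psi_j))$ has rank less than $h$ form a set of codimension at least
\begin{equation}\label{eq:codim}
(r-h+1)(n-r).
\end{equation}
To see this, suppose that the $\varphi_i$ span a space of dimension $q$ modulo the left kernel. If $q<r$, this has codimension at least $(r-q)(n-r)$. If $q\ge h$, the rank condition on the $\psi_j$ has codimension $(q-h+1)(n-h+1)$. In all cases the total is at least \eqref{eq:codim}.

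We apply this estimate twice. The pairs $(\lambda,k)$ form a set of dimension at most $2h^2a+h$, and $n\ge a/J-2$. So \eqref{eq:codim} exceeds this dimension for some $r$ depending only on $h$ and $J$. Hence $\rank F_l(k)<h$ implies $\rank\Omega_{\lambda,k}<r$. By Proposition~\ref{prop:rank}, the pairs with $k\ne0$ and $\rank\Omega_{\lambda,k}<r$ form a set whose dimension is bounded in terms of $h$ and $J$. For large $a$ this bound is less than $n-h$, which is \eqref{eq:codim} for $r=h$. So $\rank F_l(k)<h$ in fact implies $\rank\Omega_{\lambda,k}<h$. By Proposition~\ref{prop:rank} again, $\rank\lambda=O(1)$ for all $\lambda\in Z_l(D)$, and so $\dim Z_l(D)=O(1)$.
\end{proof}

We now come to the only place where surfaces of minimal degree must be excluded. The argument is a matrix version of the classical estimate for the dimensions of two linear systems whose sum is a given one.

\begin{proposition}\label{prop:clifford}
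Suppose that $Y$ is not a surface of minimal degree. Let $G$ be a non-zero trilinear form on $A_0\times B_0\times U$ such that the induced maps $A_0\to B_0^*\otimes U^*$ and $B_0\to A_0^*\otimes U^*$ are injective. Let $\rho$ be the rank of $G(u)$ for general $u\in\widehat Y$. Suppose that the left kernels of these general $G(u)$ span $A_0$, and that their right kernels span $B_0$. Then
\[
\dim A_0+\dim B_0<h\rho .
\]
\end{proposition}

\begin{proof}
Let $A_u$ be the left kernel of $G(u)$. For general points $x,u_1,\dots,u_i$, let $e_i$ be the dimension of the image of $A_{u_1}\cap\dots\cap A_{u_i}$ in $A_0/A_x$. Define $e_i'$ in the same way for $B_0$. Both sequences are non-increasing, and $e_0=e_0'=\rho$.

Suppose that $\alpha\ne0$ lies in $h-1$ general left kernels. Then $G(\alpha,\cdot,\cdot)=\xi\otimes\ell$, where $\ell$ defines the hyperplane through the $h-1$ points and $0\ne\xi\in B_0^*$. So $\xi$ vanishes on all general right kernels, which is impossible. Hence
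\[
\dim A_0=\sum_{i=0}^{h-2}e_i,\qquad\text{and likewise}\qquad\dim B_0=\sum_{i=0}^{h-2}e'_i .
\]

A general linear section of $Y$ of codimension two either has positive dimension or consists of $\deg Y\ge h-1$ points. By the general position theorem, it therefore contains points $u_1,\dots,u_{h-2},x$, any $h-2$ of which span the linear space and are general points of $Y$. Let $1\le i\le h-3$. Let $\alpha$ lie in the left kernels at $u_1,\dots,u_i$, and let $\beta$ lie in the right kernels at $u_{i+1},\dots,u_{h-2}$. The linear form $G(\alpha,\beta,\cdot)$ vanishes at all the $u_j$, and hence at $x$. Since $G(x)$ induces a perfect pairing of spaces of dimension $\rho$, we obtain
\[
e_i+e'_{h-2-i}\le\rho\qquad(1\le i\le h-3).
\]
By monotonicity we also have $e_{h-2}+e'_{h-2}\le\rho$. Adding these inequalities to $e_0+e_0'=2\rho$ gives $\dim A_0+\dim B_0\le h\rho$.

Suppose that equality holds. Then
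\[
e_{h-2}+e'_{h-2}=e_1+e'_{h-3}=e_{h-3}+e'_1=\rho,
\]
so $e_1=e_{h-2}$ and $e'_1=e'_{h-2}$. As $h\ge4$, we have $e_1=e_2$. This means that the image of $A_u$ in $A_0/A_x$ does not depend on the general point $u$. Since the $A_u$ span $A_0$, it follows that $e_1=\rho$. In the same way $e'_1=\rho$. This contradicts $e_{h-2}+e'_{h-2}=\rho$.
\end{proof}

\begin{proposition}\label{prop:injective}
Suppose that $Y$ is not a surface of minimal degree. Let $J$ be sufficiently large in terms of $h$, and let $a$ be large. Suppose that $b\le(h-1-\varepsilon)a$, that $s$ is a critical value, and that $|n_l-s/J|<1$ for all $l$. If $D$ is general, then no non-zero $F\in\Lambda(D)$ satisfies $F_1(k)=0$ for all $k\in K_1$.
\end{proposition}

\begin{proof}
We have $\chi=N-sd+sv$ and $|N-sd|<d$. It follows that \eqref{eq:range} holds for $D$, and also after one $n_l$ is lowered by one. Suppose that $F$ is a form as in the statement.

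Let $l\ne1$. The configuration $D$ is obtained from a general configuration $D^-$, with $n_l$ lowered by one, by adding general vectors $\alpha\in A$ and $\beta\in B$ to the $l^{\mathrm{th}}$ subspaces. The forms $G\in\Lambda(D^-)$ with $G_1(K_1)=0$ make up a linear subspace of $Z_1(D^-)$, which has dimension at most $C$ and contains $F$. As $G$ runs over the members with $\rank G(u_l)\ge C$, the left kernels of the $G(u_l)$ sweep out a set of dimension at most $(C-1)+(a-C)<a$. The general vector $\alpha$ avoids this set. Thus $\rank F(u_l)<C$ for all $l\ne1$.

The points $u_2,\dots,u_{h+1}$ span $U$. So $F$ is the pull-back of a form $G$ on $A_0\times B_0\times U$ by surjections $\pi:A\to A_0$ and $\pi':B\to B_0$, where $A_0$ and $B_0$ have dimension at most $\rho_0=hC$ and inject into $B_0^*\otimes U^*$ and $A_0^*\otimes U^*$. Let $\rho\le\rho_0$ be the general rank of $G$ on $Y$. The forms $G$ depend on at most $C'=h\rho_0^2$ parameters, and the $u_l$ are general. Hence $G(u_l)$ has rank $\rho$ for all but at most $C'$ indices $l$. Call these indices good. Their total weight is
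\[
s'=\sum_{l\text{ good}}n_l\ge\Bigl(1-\frac{C'+1}{J}\Bigr)s .
\]
Since $s\ge(1+\kappa)b$, we have $s'\ge b$ if $J$ is large. So the $A_l$ with good $l$ span $A$, and $\pi(A_l)$ lies in the left kernel of $G(u_l)$. Therefore the general left kernels of $G$ span $A_0$. The same holds on the right.

Fix the points $u_l$. The pairs $(G,\pi)$ depend on at most $C'+a\dim A_0$ parameters. For a given pair and a good $l$, the condition on $A_l$ has codimension $n_l\rho$ in the Grassmannian, if it can be satisfied at all. As the $A_l$ are general, we get $s'\rho\le C'+a\dim A_0$. Similarly $s'\rho\le C'+b\dim B_0$. Since $s/a+s/b=h-\chi/(ab)$, these give
\[
\dim A_0+\dim B_0\ge\Bigl(1-\frac{C'+1}{J}\Bigr)\Bigl(h-\frac{\chi}{ab}\Bigr)\rho-\frac{2C'}{a}.
\]
If $J>2h\rho_0(C'+1)$ and $a$ is large, the right hand side exceeds $h\rho-1$. This contradicts Proposition~\ref{prop:clifford}.
\end{proof}

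\section{Numeric conditions for $\sigma_s(X)$ to have the expected dimension}

\begin{theorem}\label{th:interior}
Suppose that $Y$ is not a surface of minimal degree, that $a$ is large, and that $b\le(h-1-\varepsilon)a$. Then every secant variety of $X$ has the expected dimension.
\end{theorem}

\begin{proof}
Let $s$ be a critical value, and let $D$ be as in Proposition~\ref{prop:injective}. The cone $Z=\bigcup_lZ_l(D)$ has dimension at most $C$, and it does not depend on the bases. By Proposition~\ref{prop:injective}, a non-zero $F\in Z$ satisfies $F(\alpha,\beta,K_1)\ne0$ for general $(\alpha,\beta)\in A_1\times B_1$. So the conditions given by a general pair $(\alpha_i,\beta_i)$ with $i\in S_1$ lower the dimension of any non-zero closed subcone of $Z$. Since $n_1\ge C$, the conditions \eqref{eq:normal} have no non-zero solution in $Z$.

By Proposition~\ref{prop:dependent}, they have maximal rank on $\Lambda(D)$. Their space of solutions thus has dimension $\max\{0,\dim\Lambda(D)-sv\}$. By Proposition~\ref{prop:small} and the inequality $b\le s$, this is at most $\max\{0,\chi-sv\}=\max\{0,N-sd\}$. We conclude by Proposition~\ref{prop:limit}.
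\end{proof}

When $b$ is close to the unbalanced range, $s-b$ can be too small for large collisions to keep $\sQ$ semistable. In that case we use collisions only to study $\sP$, and then separate the points again.

\begin{theorem}\label{th:boundary}
Suppose that $a$ is large and that $(h-1-\varepsilon)a\le b\le(h-1)a-v$. Then every secant variety of $X$ has the expected dimension.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:cone} and semicontinuity, we may assume that $Y=Y_0$. Let $s$ be a critical value, and put $q=(h-1)a-s$. By \eqref{eq:critical}, we have $s\ge b$ and $v\le q\le\varepsilon a$. Take $J=8h$ and $|n_l-s/J|<1$. Then $5n_l\le a\le s-a$ and $n_l\ge vq$. Let $\sP=\sE(A_\bullet)$ for general subspaces. Both $\sP$ and $\sP^-$ are semistable, and $\sP$ has slope $h-1-q/a$. So for every $x\in\C$ the space
\[
H_x=\Hom(\sP,\sL(-x))
\]
has dimension $q$. To $\varphi\in\Hom(\sO(x),\sP)$ we associate the map $f(\varphi)\in\Hom(K,H_x^*)$ given by $f(\varphi)(k)(\eta)=k(\eta\varphi)$.

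We claim that $f$ is onto. Put $\sM=\sL(-x)$. If the claim fails, there are independent $\eta_1,\dots,\eta_r\in H_x$ and non-zero $k_1,\dots,k_r\in K$, with $1\le r\le v$, such that $\sum k_j(\eta_j\varphi)=0$ for all $\varphi$. The $k_j$ define a non-split extension
\[
0\to\sO(x)\to\sW\to\sM^{\oplus r}\to0,
\]
and by duality the map $(\eta_j):\sP\to\sM^{\oplus r}$ lifts to $\sW$. The image $\sI$ of the lift has rank less than $h$ and slope at least $h-1-\varepsilon$. Since its degree is an integer, its slope is at least $h-1=\deg\sM$. Hence $\sI\cap\sO(x)=0$, and $\sI$ maps isomorphically onto a direct summand of $\sM^{\oplus r}$. As the $\eta_j$ are independent, this summand is all of $\sM^{\oplus r}$. So the extension splits, which is a contradiction.

Surjectivity is an open condition and $n_l\ge vq$. So by Proposition~\ref{prop:bundles}(ii), the map $A_l\to\Hom(K,H_{y_l}^*)$ induced by $f$ is onto for every $l$. Let $\mathcal U$ be the variety of triples $(x,\alpha,\varphi)$ of Proposition~\ref{prop:bundles}(iii), and consider
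\[
(x,\alpha,\varphi)\longmapsto\bigl(f(\varphi(\alpha_i))\bigr)_i\in\bigoplus_{i=1}^s\Hom(K,H_{x_i}^*).
\]
On the fiber of $\mathcal U$ over $x^0$ this map is a submersion at the base point, since each $\alpha_i$ can move freely in its subspace $A_l$. As $\mathcal U$ is smooth over the hyperplane, the same holds on nearby fibers. Fix such a fiber, with distinct points $x_1,\dots,x_s$. We have shown that the $\alpha_i$ can be chosen so that $\sE(\alpha,x)\cong\sP$ and the maps $f_i=f(\varphi(\alpha_i))$ are general.

Choose general $\beta_i\in B$, and put $\sQ=\sE(\beta,x)^\vee\otimes\sL$. Let $\psi_i:\sQ\to\sL(-x_i)$ be the map defined by $\beta_i$. The forms that vanish on the tangent spaces at the points $\alpha_i\otimes\beta_i\otimes\gamma(x_i)$ are the $\lambda\in\Hom(\sP,\sQ)$ such that each $\psi_i\lambda\in H_{x_i}$ is annihilated by the $v$ general linear forms in $f_i(K)$. By Rado's theorem~\cite{Ra}, general vectors taken from subspaces $E_1,\dots,E_r$ span a space of dimension $\min_S\{\dim\sum_{i\in S}E_i+r-|S|\}$. So our forms make up a space of dimension
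\begin{equation}\label{eq:rado}
\max_{S\subset\{1,\dots,s\}}\bigl\{\dim\Lambda_S-v(s-|S|)\bigr\},\qquad
\Lambda_S=\{\lambda\mid\psi_i\lambda=0\text{ for }i\in S\}.
\end{equation}

Let $j=|S|$. If $j\ge b$, then $\Lambda_S=0$. Otherwise $\Lambda_S=\Hom(\sP,\sQ_S)$, where $\sQ_S$ is defined like $\sQ$, using the other $s-j$ vectors in $B/\langle\beta_i\mid i\in S\rangle$. Since $s-j\ge b-j$, this bundle is semistable by Proposition~\ref{prop:bundles}(i). The Euler characteristic of $\sP^\vee\otimes\sQ_S$ is $\chi-jq$. There are three cases.
\begin{itemize}
\item[-] If $\chi-jq<0$, then $\Lambda_S=0$.
\item[-] If $\chi-jq=0$, then $\dim\Lambda_S\le\hom(\sP^-,\sQ_S)=b-j\le v(s-j)$.
\item[-] If $\chi-jq>0$, then $\dim\Lambda_S=\chi-jq\le\chi-jv$.
\end{itemize}
Hence \eqref{eq:rado} is at most $\max\{0,\chi-sv\}=\max\{0,N-sd\}$.
\end{proof}

Theorems~\ref{th:interior} and~\ref{th:boundary} cover all $b\le c+1$, and Remark~\ref{rem:unbalanced} covers the other values of $b$. A variety of dimension at least two with $h\le3$ is the plane, which has minimal degree. We have thus proved our main result.

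\begin{theorem}\label{th:main}
For every $r$ there is an integer $m_0(r)$ with the following property. Let $Y\subset\P^r$ be an irreducible non-degenerate variety of dimension at least two that is not a surface of minimal degree, and let $m_0(r)\le m\le n$. Then $\P^m\times\P^n\times Y$ has a defective secant variety if and only if
\[
n\ge r(m+1)-\dim Y+2 .
\]
For all smaller $n$, the generic rank is
\[
\left\lceil\frac{(m+1)(n+1)(r+1)}{m+n+\dim Y+1}\right\rceil .
\]
\end{theorem}

Among Segre-Veronese surfaces, those of minimal degree are $\P^2$ in degree $1$ or $2$ and $\P^1\times\P^1$ in bi-degree $(1,e)$. This gives the following consequence.

\begin{corollary}
Let $Y$ be a Segre-Veronese variety other than $\P^1$ in any degree, $\P^2$ in degree $1$ or $2$, and $\P^1\times\P^1$ in bi-degree $(1,e)$. If $m$ and $n$ are large in terms of $Y$, then the Segre-Veronese variety $\P^m\times\P^n\times Y$ has a defective secant variety if and only if it is unbalanced. In particular, this holds whenever the product has at least five factors.
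\end{corollary}

The varieties excluded here are the ones that appear in the series recalled in the introduction. The next example shows that no surface of minimal degree can be removed from the exceptions in Theorem~\ref{th:main}.

\begin{example}\label{ex:minimal}
A surface of minimal degree is the plane, a quadric, the Veronese surface, or a rational normal scroll (possibly a cone) with $h\ge5$. For the plane, $X$ is defective when $a=b\ge3$ is odd~\cite{St}. For the smooth quadric, $X$ is defective when $a=b$ (see~\cite{AOP}), and the same holds for the quadric cone by semicontinuity.

In the other cases we use the construction of~\cite{CGG,AB}. There are spaces $U_1$ and $U_2$ of rational functions on $\widehat Y$ with $U_1U_2\subset U^*$. Their dimensions are $(3,3)$ for the Veronese surface and $(h-2,2)$ for a scroll. For $j\ge1$, take $(a,b)=(j,j)$ in the first case and $(a,b)=(2j,(h-2)j)$ in the second. Let $s+1=a\dim U_1=b\dim U_2$.

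Given $s$ general points of $X$, there are non-zero elements of $A^*\otimes U_1$ and $B^*\otimes U_2$ that vanish at them. Their product is a non-zero trilinear form that vanishes on the $s$ tangent spaces. So $\sigma_s(X)$ does not fill the ambient space. On the other hand $s\ge a+b$, and hence $N=(s+1)(a+b)\le s(a+b+1)=sd$. Thus $\sigma_s(X)$ is defective, although $X$ is balanced for large $j$.
\end{example}

\begin{remark}
We have not computed $m_0(r)$. The results above do not cover curves $Y$, and they do not list all the defective pairs $(m,n)$ for a surface of minimal degree. Nor do they apply to Segre-Veronese varieties that lack two large linear factors, so they fall short of the full classification.
\end{remark}

\end{document}
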